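\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{theoi}{Theorem}
\newtheorem{coroi}[theoi]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\wt}{\widetilde}
\newcommand{\gd}{\gamma d}
\newcommand{\bH}{\overline{H}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title[A decomposition theorem in $L_2$ cohomology]{A decomposition theorem for the $L_2$ cohomology of infinite covering spaces of projective manifolds, and Atiyah's integrality question}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the reduced $L_2$ cohomology of any Galois covering space of a complex projective manifold is graded by the $\Gamma$-dimension of supports. This is a decomposition theorem for the Shafarevich morphism which does not require that morphism to exist. For a torsion-free deck group, we deduce that all $L_2$ Betti numbers are integers if the dimension is at most three and, in any dimension, if the covering contains no infinite chain of compact subvarieties. No linearity or residual finiteness is assumed.

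\noindent 2020 AMS Classification: 32J27, 32Q30, 14C30, 14F35, 58J22.

\noindent Keywords: $L_2$ Betti numbers, Atiyah conjecture, Shafarevich map, decomposition theorem, Hodge--Riemann relations.
\end{abstract}

\maketitle

This article describes the $L_2$ cohomology of an infinite covering space of a projective manifold in terms of the compact subvarieties of that space. It then applies the description to Atiyah's question \cite{Ati} on the values of $L_2$ Betti numbers.

Gromov \cite{Gro2} showed that the $L_2$ cohomology of a K\"ahler hyperbolic manifold lives in the middle degree. With a view to singular varieties, Eyssidieux \cite{Eys}, following Dingoyan \cite{Din}, developed $L_2$ cohomology with constructible and Hodge module coefficients. One would like to apply such a theory to the Shafarevich morphism, which contracts the compact subvarieties of the covering, together with the decomposition theorem of \cite{BBD}. This morphism exists for linear fundamental groups \cite{EKPR}. In general one has only a rational map \cite{Cam,Kol1}, and a universal covering may contain an infinite chain of compact curves \cite{OA1}. We show that the decomposition exists all the same.

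\vskip 0.3cm

Let $X$ be a connected complex projective manifold of dimension $n$ and let $\wt X\to X$ be a Galois covering with group $\Gamma$. Write $\bH^j(\wt X)$ for its reduced $L_2$ cohomology and $b_j^{(2)}=\dim_\Gamma\bH^j(\wt X)$. For an irreducible subvariety $W\subset X$, with preimage $\wt W$, the \emph{$\Gamma$-dimension} $\gd(W)$ is the least codimension in $\wt W$ of an irreducible compact analytic subset through a very general point. Restrictions to $W$ and Gysin maps from $W$ are taken through a resolution of $W$. Define:
\begin{itemize}
\item $N_s\subset \bH^\bullet(\wt X)$, the closed span of the Gysin images from all $W$ with $\gd(W)\le s$;
\item $T_s\subset \bH^\bullet(\wt X)$, the space of classes which restrict to zero on all such $W$.
\end{itemize}

\begin{theoi}\label{thm1}
Put $H_s=N_s\cap T_{s-1}$.
\begin{enumerate}
\item For all $s$, $\bH^\bullet(\wt X)=N_s\oplus T_s$. For every K\"ahler metric on $X$, this sum is orthogonal and compatible with the Hodge decomposition and with the Lefschetz operators $L$ and $\Lambda$.
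\item The grading $\bH^\bullet(\wt X)=\bigoplus_{s=0}^{\gd(X)}H_s$ is preserved by pull-backs and Gysin maps.
\item The degree $j$ part $H^j_s$ is the closed span of the Gysin images of the spaces $H_s(W)$, for the subvarieties $W\subset X$ such that
$$\gd(W)=s\quad\text{and}\quad 2\dim W-s\ge n+|j-n| .$$
\end{enumerate}
\end{theoi}

Thus $H_s$ plays the role of the summands with $s$-dimensional support. If $\gd(X)=n$, all cohomology outside the middle degree comes from proper subvarieties swept out by large compact families. The number
$$\delta=\max_W\,\bigl(2\dim W-\gd(W)\bigr)-n$$
is the defect of semismallness of the Shafarevich morphism when the latter exists.

\begin{coroi}\label{cor2}
One has $b_j^{(2)}=0$ for $|j-n|>\delta$. There is no non-zero $L_2$ holomorphic $p$-form on $\wt X$ for $p<\gd(X)$.
\end{coroi}

For abelian coverings this is a form of generic vanishing \cite{GL,PS,DL}. The case of a covering without compact curves contains Singer's conjecture for aspherical projective manifolds. The second assertion gives, by Atiyah's index theorem, the inequality $\chi(X,K_X)\ge0$ conjectured by Koll\'ar \cite{Kol2} when $\gd(X)=n$. For the linear case of this inequality see \cite{DW}, and for weakly K\"ahler hyperbolic manifolds see \cite{BDET}. Our main concern is the cohomology which does not vanish.

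Say that $\wt X$ has \emph{no infinite chain} if the union of the connected compact analytic subsets through any given point is a compact analytic subset. This holds if $\wt X$ is holomorphically convex. It also holds if $\wt X$ contains no compact curve, which does not imply holomorphic convexity \cite{OA2}.

\begin{theoi}\label{thm3}
Assume that $\Gamma$ is torsion-free.
\begin{enumerate}
\item If $\wt X$ has no infinite chain, then all the $b_j^{(2)}$ are integers.
\item In all cases $b_0^{(2)},b_1^{(2)},b_2^{(2)}$ are integers. If $n\le3$, all the $b_j^{(2)}$ are integers.
\end{enumerate}
\end{theoi}

The usual integrality theorems concern arbitrary finite complexes and special groups, for instance those of \cite{Lin} or hyperbolic groups \cite{Hyp}. Here the torsion-free group is arbitrary and integrality comes from the geometry. For general groups and manifolds, $L_2$ Betti numbers can be irrational \cite{Aus,PSZ}.

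The first $L_2$ Betti number of a K\"ahler manifold with infinite $\Gamma$ comes from a curve \cite{Gro1,ABR}. Here is the analogue in degree two, in which $\Gamma$ may have torsion.

\begin{theoi}\label{thm4}
If $\gd(X)\ge3$, then
$$b_2^{(2)}=\sum_E\frac1{|\Gamma_E|},$$
where $E$ runs over the $\Gamma$-orbits of compact irreducible divisors of $\wt X$ and $\Gamma_E$ is the stabilizer. If the group $\pi_1(X)$ has positive second $L_2$ Betti number, then $\gd(X)\le2$ for the universal covering.
\end{theoi}

Everything rests on a statement about coverings which need not be Galois.

\begin{theoi}\label{thm5}
Let $Y$ be any covering space of a projective manifold, with the pull-back of a Hodge metric. Let $T(Y)\subset\bH^\bullet(Y)$ be the space of classes whose pull-back under every holomorphic map from a projective manifold to $Y$ is zero. Then $T(Y)$ is stable under $\Lambda$.
\end{theoi}

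The proof studies the Hodge norm of a class as a function of the K\"ahler class, on blow-ups of $Y$. This function turns out to be convex, and therefore monotone. We combine this with the existence of $L_2$ sections vanishing to arbitrarily high order along a compact submanifold. Playing an infinite-dimensional space of sections against finitely many jet conditions is an idea of Napier and Ramachandran \cite{NR}, in the line of Nori \cite{Nor}. That decomposition theorems are governed by the non-degeneracy of intersection forms is the point of view of de Cataldo and Migliorini \cite{dCM}.

\vskip 0.2cm

The first section fixes notation and recalls the results we use. The second establishes the convexity of Hodge norms. Theorem \ref{thm5} is proved in the third section, and Theorem \ref{thm1} in the fourth. The fifth section treats degree two and the sixth proves integrality. We end with the cases left open.

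\section{Preliminaries}

\subsection{$L_2$ Hodge theory}

Let $(Y,A)$ be a complete K\"ahler manifold of dimension $N$. The space $\bH^j(Y)$ of closed $L_2$ forms modulo the closure of the exact ones depends only on the quasi-isometry class of $A$. It maps continuously to $H^j(Y,\C)$. Bounded closed forms act on it by wedge product, and those which have a bounded primitive act by zero.

We use the following facts \cite[\S1]{Gro2}. Classes have unique harmonic representatives, which define the norm $\|\cdot\|_A$. Poincar\'e duality and the Hodge decomposition hold, and $\bH^{p,q}$ consists of the classes having a closed $L_2$ representative of type $(p,q)$. The bounded operators $L$ and $\Lambda$ generate an action of $\mathfrak{sl}_2$. The Hodge star is expressed in terms of this action and of the types.

If $p+q=N-r$ with $r\ge0$, then $A^r:\bH^{p,q}\to\bH^{p+r,q+r}$ is an isomorphism. For primitive $\xi\in\bH^{p,q}$, meaning $A^{r+1}\xi=0$, the Hodge--Riemann relations read
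\begin{equation}\label{HR}
\epsilon_{p,q}\int_Y\xi\,\bar\xi\,A^r=r!\,\|\xi\|_A^2,\qquad \|A^r\xi\|_A=r!\,\|\xi\|_A .
\end{equation}
Here $\epsilon_{p,q}=i^{p-q}(-1)^{(p+q)(p+q-1)/2}$, so that $\epsilon_{p+1,q+1}=-\epsilon_{p,q}$.

\subsection{$\Gamma$-varieties}

A \emph{$\Gamma$-variety} is a projective variety $V$, possibly reducible, with a principal $\Gamma$-covering $\wt V\to V$, possibly disconnected. It is a \emph{$\Gamma$-manifold} if $V$ is smooth and irreducible. A morphism of $\Gamma$-varieties is a morphism $V'\to V$ with an identification of $\wt V'$ with the pull-back of $\wt V$. The map $\wt V'\to\wt V$ is then proper. We define $\gd(V)$ as in the introduction, taking the maximum over the components, with $\gd(\emptyset)=-1$.

By \cite{Cam,Kol1}, a $\Gamma$-manifold $V$ has a smooth birational model $V'$ with a fibration $V'\to R$ onto a projective manifold of dimension $\gd(V)$, whose general fibres lift to compact submanifolds of $\wt V'$. This is the \emph{$\Gamma$-reduction}. For every morphism $V'\to V$ of $\Gamma$-varieties,
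\begin{equation}\label{mono}
\gd(V')\le\gd(V),\quad\text{with equality if the morphism is surjective.}
\end{equation}
Indeed, the surjective case follows by taking images and preimages of compact sets. It reduces the claim to a subvariety $V'$ of a manifold $V$. Limits of lifted general fibres give a compact analytic set of pure codimension $\gd(V)$ through each point of $\wt V$, and we intersect it with $\wt V'$.

The definitions of $N_s$, $T_s$ and $H_s$ apply to any $\Gamma$-manifold $V$, and we prove Theorem \ref{thm1} in that generality. One may use all morphisms $W\to V$ from $\Gamma$-manifolds with $\gd(W)\le s$. Such a morphism factors, after a modification $\mu$ of $W$, through a resolution of its image, and $\mu_*\mu^*=\mathrm{id}$.

\subsection{Constructible coefficients}

Let $K$ be a constructible complex on a $\Gamma$-variety $S$ and $U\subset S$ a Zariski open set. We write $\bH^j(U,K)$ for the reduced $L_2$ cohomology of $K$ on $\wt U$, as constructed in \cite[\S\S1, 4.1]{Eys}. It is the reduced quotient of the cohomology of $K|_U$ twisted by the local system $\ell^2\Gamma$.

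It is a Hilbert $\Gamma$-module of finite type, functorial in $K|_U$ and compatible with proper direct images. For a $\Gamma$-manifold, $\bH^j(V,\C)=\bH^j(\wt V)$. The index theorem gives
\begin{equation}\label{index}
\sum_j(-1)^j\dim_\Gamma\bH^j(S,K)=\chi(S,K).
\end{equation}
If $U$ is smooth and affine and $K|_U$ is a local system, then $\bH^j(U,K)=0$ for $j>\dim U$, by the Andreotti--Frankel theorem. For $\Gamma$-dimensions we refer to \cite{Luc}.

We need one consequence of $L_2$ mixed Hodge theory, the lowest weight case of \cite[Theorem 3]{Din}.

\begin{prop}[Dingoyan]\label{ding}
Let $D=\bigcup D_i$ be a simple normal crossing divisor in a $\Gamma$-manifold $V$. The kernel of $\bH^j(V,\C)\to\bH^j(V\setminus D,\C)$ is the closure of the image of the Gysin map $\bigoplus_i\bH^{j-2}(\wt D_i)\to\bH^j(\wt V)$.
\end{prop}

\section{The Hodge norm as a function of the K\"ahler class}

In this section and the next, $Y$ is a connected non-compact covering space of a projective manifold of dimension $N$. We denote by $\mathcal L$ the pull-back of an ample hermitian line bundle and by $\omega>0$ its Chern form.

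\subsection{Models}

\begin{defi}
A \emph{model} is a map $\mu:Y'\to Y$ composed of finitely many blow-ups of compact submanifolds, together with a compact simple normal crossing divisor $\bigcup E_i\subset Y'$ containing the exceptional locus.
\end{defi}

Bounds on $Y'$ refer to any metric equal to $\omega$ outside a compact set. Pull-back of smooth forms defines $\mu^*$ on $\bH^\bullet$. Push-forward of currents, regularized on a compact set, defines $\mu_*$, and $\mu_*\mu^*=\mathrm{id}$. We usually omit $\mu^*$.

Let $c(E_i)$ be a Chern form of $\mathcal O(E_i)$ for a metric which is trivial outside a compact set. It can be chosen with support in any neighbourhood of $E_i$. Let $\cV(Y')$ be the real vector space of the forms
$$a\,\omega+\sum_i a_i\,c(E_i)+dd^c\varphi,$$
where $\varphi$ is smooth and $d\varphi$, $dd^c\varphi$ are bounded. An element of $\cV(Y')$ is called \emph{K\"ahler} if it is uniformly positive. Such elements exist, and they are complete and mutually quasi-isometric. Let $\cP(Y')$ be the convex cone generated by the semipositive elements of $\cV(Y')$, the $c(E_i)$, and the forms $dd^c\varphi$ as above.

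Fix $r\ge1$, a bidegree with $p+q=N-r$, and $\epsilon=\epsilon_{p,q}$. Fix also a class
$$\eta\in T(Y)\cap\bH^{p+r,q+r}(Y)\quad\text{such that}\quad\omega\,\eta=0 .$$
The $E_i$ are projective, so $\eta|_{E_i}=0$. Hence $\eta$ is exact on a tubular neighbourhood of $E_i$, and $c(E_i)\eta=0$. It follows that, on every model,
\begin{equation}\label{killed}
M\eta=0\ \text{ in }\bH^\bullet(Y')\quad\text{for all }M\in\cV(Y').
\end{equation}
For a K\"ahler $A\in\cV(Y')$, let $\xi_A\in\bH^{p,q}(Y')$ be the solution of $A^r\xi_A=\eta$. It is $A$-primitive by \eqref{killed}. Put
$$g(A)=\epsilon\int_{Y'}\xi_A\,\bar\eta=\frac{\|\eta\|_A^2}{r!},\qquad \ell_A(M)=\epsilon\int_{Y'}\xi_A\,\bar\xi_A\,A^{r-1}M .$$
Multiplication by $A^r$ is an invertible operator depending polynomially on $A$. So $g$ is smooth on each finite-dimensional family of K\"ahler forms. It is homogeneous of degree $-r$.

\subsection{Convexity and monotonicity}

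\begin{lem}\label{convex}
The derivative of $g$ at $A$ in the direction $M\in\cV(Y')$ is $-r\,\ell_A(M)$. The function $g$ is convex.
\end{lem}

\begin{proof}
Write $\xi=\xi_A$ and differentiate along $A+\lambda M$. The equation $A^r\xi=\eta$ gives $\dot\xi=-r\zeta$, where $\zeta\in\bH^{p,q}$ is defined by $A^r\zeta=A^{r-1}M\xi$. Therefore $\dot g=\epsilon\int\dot\xi\,\bar\xi A^r=-r\,\ell_A(M)$.

By \eqref{killed}, $A^{r+1}\zeta=M\eta=0$. So $\zeta$ is primitive and $Q=\epsilon\int\zeta\bar\zeta A^r\ge0$. Differentiating again,
$$\ddot g=2r^2Q-r(r-1)\,\epsilon\int (M\xi)\,\overline{(M\xi)}\,A^{r-2},$$
where the last term is absent if $r=1$. For $r\ge2$, the class $\zeta'=M\xi-A\zeta$ has type $(p+1,q+1)$ and satisfies $A^{r-1}\zeta'=0$. It is thus primitive, and \eqref{HR} gives
$$\epsilon\int (M\xi)\,\overline{(M\xi)}\,A^{r-2}=Q+\epsilon\int\zeta'\,\bar\zeta'A^{r-2}\le Q .$$
Hence $\ddot g\ge r(r+1)Q\ge0$.
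\end{proof}

\begin{lem}\label{positive}
For every K\"ahler $A$, the linear form $\ell_A$ is non-negative on $\cP(Y')$. Moreover $\ell_A(c(E_i))=0$ only if $\xi_A|_{E_i}=0$. In particular $g(A')\le g(A)$ whenever $A,A'$ are K\"ahler and $A'-A\in\cP(Y')$.
\end{lem}

\begin{proof}
Let $M$ be K\"ahler. The convex function
$$\lambda\mapsto g(A+\lambda M)=\lambda^{-r}g(M+A/\lambda)$$
tends to $0$ at infinity. It is therefore non-increasing on $[0,\infty)$, and $\ell_A(M)\ge0$. A semipositive $M$ is handled by applying this to $M+tA$ and letting $t\to0$.

On the compact manifold $E_i$, of dimension $N-1$, we have $A^r\xi_A|_{E_i}=\eta|_{E_i}=0$. So $\xi_A|_{E_i}$ is primitive. By \eqref{HR} on $E_i$,
$$\ell_A(c(E_i))=\epsilon\int_{E_i}\xi_A\bar\xi_AA^{r-1}=(r-1)!\,\|\xi_A|_{E_i}\|^2 .$$
The last assertion follows by integrating along the segment from $A$ to $A'$.
\end{proof}

\subsection{Change of model}

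Let $\nu:Y''\to Y'$ be a further sequence of blow-ups, such that $Y''$ is a model whose divisor contains the preimage of $\bigcup E_i$.

\begin{lem}\label{limit}
Let $A\in\cV(Y')$ and $A''\in\cV(Y'')$ be K\"ahler, and put $A_t=\nu^*A+tA''$. Then $g(A_t)\to g(A)$ as $t\to0^+$.
\end{lem}

\begin{proof}
Let $\alpha$ be a smooth $L_2$ form on $Y'$. Since $A_t\ge\nu^*A$, the pointwise norm of $\nu^*\alpha$ for $A_t$ is at most its norm for $\nu^*A$. By dominated convergence, the $L_2$ norm of $\nu^*\alpha$ for $A_t$ tends to that of $\alpha$ for $A$.

Apply this to the $A$-harmonic representatives of $\eta$ and of $\xi_A$. We obtain
$$\limsup\|\eta\|_{A_t}\le\|\eta\|_A,\qquad\limsup\|\nu^*\xi_A\|_{A_t}\le\|\xi_A\|_A .$$
On the other hand, by Cauchy--Schwarz and \eqref{HR},
$$\|\nu^*\xi_A\|_{A_t}\|\eta\|_{A_t}\ge\Bigl|\int\xi_A\bar\eta\Bigr|=\|\xi_A\|_A\|\eta\|_A .$$
Thus $\|\eta\|_{A_t}\to\|\eta\|_A$.
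\end{proof}

\section{Proof of Theorem \ref{thm5}}

\subsection{Sections of high multiplicity}

Let $B\subset Y$ be a compact connected submanifold. Let $Y'$ be the blow-up of $B$, with divisor $E$.

\begin{lem}\label{inflate}
For every integer $k\ge1$ there is a model $\nu:Y''\to Y'$ such that $\nu^*(\omega-k\,c(E))\in\cP(Y'')$.
\end{lem}

\begin{proof}
Let $\mathcal H$ be the Hilbert space of $L_2$ holomorphic sections of $\mathcal L^m$ on $Y$. Let $\beta=\sum|s_j|^2$ for an orthonormal basis $(s_j)$. Since $Y$ covers a compact manifold, H\"ormander's estimates \cite[Chapter VIII]{Dem} give $\beta\ge c>0$ if $m$ is large enough. Fix such an $m$.

The sections vanishing to order $mk$ along the compact set $B$ form a closed subspace $\mathcal H_k$ of finite codimension. The corresponding function is $\beta_k=\beta-\sum|\sigma_i|^2$, where $(\sigma_i)$ is a finite orthonormal basis of $\mathcal H_k^\perp$. Each $\sigma_i$ tends to zero at infinity, by the mean value inequality. Hence $\beta_k\ge c/2$ outside a compact set. There the first two derivatives of $\log\beta_k$ are bounded, by Cauchy's estimates.

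In particular, the base ideal of $\mathcal H_k$ is a coherent ideal with compact cosupport. By Hironaka's theorem it becomes $\mathcal O(-G)$ on a model $Y''\to Y'$. Here $G$ is supported on the divisor of the model and $G\ge mk\,\nu^*E$. On $Y''$, the Poincar\'e--Lelong formula gives
$$\omega+\tfrac1m\,dd^c\log\beta_k=M+\tfrac1m[G],$$
with $M$ smooth and semipositive. Thus $M=\omega-\frac1m c(G)+dd^c\varphi$, where $\varphi$ is smooth and equals $\frac1m\log\beta_k$ outside a compact set. So $M\in\cV(Y'')$. Up to a term $dd^c\varphi$, the form $\nu^*(\omega-k\,c(E))$ is the sum of $M$ and of the Chern form of the effective divisor $G/m-k\,\nu^*E$.
\end{proof}

\begin{prop}\label{key}
Let $\eta$ be as in Section 2. Write $\eta=\omega^r\theta$ with $\theta\in\bH^{p,q}(Y)$. Then $\theta|_B=0$.
\end{prop}

\begin{proof}
Choose a K\"ahler form $A=\omega-a\,c(E)$ on $Y'$. Fix $k$, and take $Y''$ as in Lemma \ref{inflate}, with a K\"ahler form $A''$. For small $\lambda>0$ the form $A'=A+\lambda(\omega-k\,c(E))$ is K\"ahler on $Y'$. Lemma \ref{positive} on $Y''$ gives
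$$g(\nu^*A'+tA'')\le g(\nu^*A+tA'')\qquad(t>0).$$
By Lemma \ref{limit}, $g(A')\le g(A)$. Differentiating at $\lambda=0$ yields
$$0\le k\,\ell_A(c(E))\le\ell_A(\omega).$$
The form $A$ does not depend on $k$. So $\ell_A(c(E))=0$, and $\xi_A|_E=0$ by Lemma \ref{positive}.

The class $\xi_A$ is then represented by a smooth closed $L_2$ form which vanishes near $E$. This form is $\mu^*\xi_0$, where $\xi_0$ is a closed $L_2$ form on $Y$ vanishing near $B$. In particular $c(E)\xi_A=0$, so that $\mu^*\eta=A^r\xi_A=\mu^*(\omega^r\xi_0)$. Applying $\mu_*$ and the hard Lefschetz theorem on $Y$, we find that $\xi_0$ represents $\theta$.
\end{proof}

\subsection{End of the proof}

Theorem \ref{thm5} can be checked on each component of $Y$, and $T(Y)=0$ if $Y$ is compact. So let $Y$ be as above. The space $T(Y)$ is stable under $L$. It is also stable under the Hodge decomposition, because pull-back to a projective manifold respects types.

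With $\eta$ and $\theta$ as in Proposition \ref{key}, we claim that $\theta\in T(Y)$. Let $B\to Y$ be a holomorphic map from a connected projective manifold $B\subset\mathbb P^m$. Its graph is a submanifold of $Y\times\mathbb P^m$. The class $\eta\,\omega_{FS}^m$ lies in $T(Y\times\mathbb P^m)$ and is killed by $\omega+\omega_{FS}$. It is a non-zero multiple of $(\omega+\omega_{FS})^{r+m}\theta$. Proposition \ref{key} on $Y\times\mathbb P^m$ shows that $\theta$ pulls back to zero on $B$, which proves the claim.

Now let $\alpha=\sum_iL^i\theta_i$ be the Lefschetz decomposition of a non-zero element of $T(Y)$ of pure type. Among the non-zero terms, let $\theta_i$ have the smallest degree, say $N-r$. Then $L^{r-i}\alpha=L^r\theta_i$. So $\theta_i\in T(Y)$, by the claim if $r\ge1$ and trivially if $r=0$. Subtracting $L^i\theta_i$ and repeating, we see that all the $\theta_i$ lie in $T(Y)$. Hence $\Lambda\alpha\in T(Y)$. \qed

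\section{The decomposition theorem}

In this section $X$ is any $\Gamma$-manifold. Classes are identified with harmonic forms.

\subsection{Stability under $\Lambda$}

\begin{prop}\label{Lambda}
For a Hodge metric on $X$, the space $T_s$ is stable under $\Lambda$.
\end{prop}

\begin{proof}
Call $\eta\in T_s$ \emph{bounded} if $\|\sum_\gamma a_\gamma\gamma^*\eta\|\le C\|a\|_{\ell^2}$ for all finitely supported $(a_\gamma)$. The orthogonal projection onto $T_s$ of a compactly supported form is bounded. So bounded vectors are dense in $T_s$, and it suffices to treat a bounded $\eta$. The form $\Lambda\eta$ satisfies the same kind of estimate.

Let $f:W\to X$ be a morphism of $\Gamma$-manifolds with $\gd(W)\le s$, and choose a Hodge metric on $W$. The manifold
$$Y=(\wt W\times\wt X)/\Gamma$$
is a covering space of $W\times X$. For $\beta\in\bH^\bullet(\wt W)$, put
$$\beta\boxtimes\eta=\sum_{\gamma\in\Gamma}\mathrm{pr}_1^*\gamma^*\beta\wedge\mathrm{pr}_2^*\gamma^*\eta .$$
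Since $\eta$ is bounded, this series converges in $L_2$ on $F\times\wt X$ for every relatively compact $F\subset\wt W$. It defines an $L_2$ harmonic form on $Y$.

Let $B\to Y$ be a holomorphic map from a connected projective manifold. Then $B$ is a $\Gamma$-manifold with morphisms $a:B\to W$ and $b:B\to X$. For every closed form $\phi$ on $B$,
\begin{equation}\label{unfold}
\int_B(\beta\boxtimes\eta)\wedge\phi=\int_{\wt B}a^*\beta\wedge b^*\eta\wedge\phi .
\end{equation}
By \eqref{mono} applied to $a$, we have $\gd(B)\le s$. Hence $b^*\eta=0$ in $\bH^\bullet(\wt B)$, and \eqref{unfold} vanishes. So $\beta\boxtimes\eta\in T(Y)$ for all $\beta$. By Theorem \ref{thm5},
$$\beta\boxtimes\Lambda\eta=\Lambda(\beta\boxtimes\eta)-(\Lambda\beta)\boxtimes\eta\ \in\ T(Y).$$
The graph of $f$ lifts to a compact submanifold of $Y$. Integrating over it gives $\int_{\wt W}\beta\wedge f^*\Lambda\eta=0$ for all $\beta$. By Poincar\'e duality, $f^*\Lambda\eta=0$.
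\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

(1) The closed subspace $T_s$ is stable under conjugation, the Hodge decomposition, $L$ and $\Lambda$. It is therefore stable under the Hodge star. Gysin maps are the transposes of pull-backs, so $N_s$ is the annihilator of $T_s$ for the Poincar\'e pairing. Hence $N_s=T_s^\perp$.

For any other K\"ahler class, both summands are stable under $L$, by the projection formula. They are then stable under the corresponding $\mathfrak{sl}_2$, and the same argument gives orthogonality.

(2) The $N_s$ increase and $N_{\gd(X)}$ is the whole space, so $\bH^\bullet=\bigoplus H_s$. For functoriality we use another description of $N_s$.

\begin{lem}\label{support}
$N_s$ is the closure of the space of classes which vanish in $\bH^\bullet(X\setminus Z,\C)$ for some Zariski closed $Z$ with $\gd(Z)\le s$.
\end{lem}

\begin{proof}
A Gysin image vanishes outside the image of its source. Conversely, let $\theta$ vanish on $X\setminus Z$, where we may assume $Z\ne X$. Take a modification $\mu$ such that $\mu^{-1}(Z)$ is a simple normal crossing divisor. Its components have $\Gamma$-dimension at most $s$, by \eqref{mono}. Apply Proposition \ref{ding} to $\mu^*\theta$, and use $\theta=\mu_*\mu^*\theta$.
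\end{proof}

Pull-backs preserve $T_s$ by definition, and $N_s$ by Lemma \ref{support} and \eqref{mono}. So they preserve $H_s$. The Poincar\'e pairing is perfect on each $H_s$, and distinct $H_s$ are orthogonal for it. By transposition, Gysin maps preserve $H_s$ too.

(3) By duality, it is enough to show that a non-zero $\eta\in H^j_s$ has non-zero restriction to some $W$ as in the statement. Replacing $\eta$ by $L^{n-j}\eta$ if $j<n$, we may assume $j\ge n$.

Since $\eta\notin T_s$, it has non-zero restriction to the resolution $W'$ of some $W$ with $\gd(W)\le s$. This restriction lies in $H_s^j(W')$, so $\gd(W)=s$. Put $d=\dim W$ and $k=2d-j$. By duality there is a non-zero $\theta\in H_s^k(W')$.

Suppose that $k<s$. Let $i:Z\to W'$ be a smooth complete intersection of very ample divisors, of dimension $k$. Then $\gd(Z)\le s-1$, so $i^*\theta=0$. But $i_*i^*\theta=L^{d-k}\theta\ne0$, a contradiction. Hence $2d-s\ge j$. \qed

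\subsection{Proof of Corollary \ref{cor2}}

The first assertion follows from (3). If $s<\gd(X)$, then $N_s$ is spanned by Gysin images from proper subvarieties, which have no component of type $(p,0)$. So $\bH^{p,0}$ lies in $H_{\gd(X)}$. By (3), a non-zero class of type $(p,0)$ then requires $W=X$ and $2n-\gd(X)\ge 2n-p$. \qed

\section{Cohomology in degree two}

\subsection{Independence of compact divisors}

The first half of the next proof is a form of Zariski's lemma.

\begin{prop}\label{divisors}
If $\gd(X)\ge2$, then $\dim_\Gamma H_0^2=\sum_E|\Gamma_E|^{-1}$, the sum being as in Theorem \ref{thm4}.
\end{prop}

\begin{proof}
By Theorem \ref{thm1}(3), $H_0^2$ is the closed span of the classes of compact divisors. Let $\mathcal D$ be a finite union of orbits of compact irreducible divisors. By continuity of $\dim_\Gamma$, it suffices to show that the class map $c:\ell^2(\mathcal D)\to\bH^2(\wt X)$ is injective.

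\emph{Step 1.} For real $a,b\in\ell^2(\mathcal D)$ put $q(a,b)=\int c(a)c(b)\omega^{n-2}$. Since $\bH^{2n}(\wt X)=0$, all classes of degree two are primitive. So $q(a,a)\le0$, with equality exactly when $c(a)=0$. For $E\ne E'$, the number $q(E,E')$ is positive if $E$ meets $E'$, and zero otherwise.

Suppose that $c(a)=0$ with $a\ne0$ real. Then $q(|a|,|a|)\ge q(a,a)=0$, so $c(|a|)=0$. If $a(E)=0$, the equation $q(|a|,E)=0$ forces $a$ to vanish on the neighbours of $E$. Thus the support of $a$ is a union of components of the incidence graph. The restriction of $a$ to such a component $\mathcal C$ is again in the kernel.

A non-zero real element of the kernel supported on $\mathcal C$ vanishes nowhere on $\mathcal C$. These elements therefore lie on a single line. It is spanned by a positive vector, which is invariant under the stabilizer $\Gamma_{\mathcal C}$. This vector is square summable and the $\Gamma_E$ are finite, so $\Gamma_{\mathcal C}$ is finite. As $\mathcal D/\Gamma$ is finite, so is $\mathcal C$.

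We have found a compact connected effective real divisor $C$ whose class in $\bH^2(\wt X)$ is zero. Its translates by $\Gamma/\Gamma_{\mathcal C}$ are disjoint.

\emph{Step 2.} Write $[C]=\kappa+dd^c\varphi$, where $\kappa$ is smooth and $\kappa,\varphi$ are compactly supported and $\Gamma_{\mathcal C}$-invariant. For $x\in\ell^2(\Gamma/\Gamma_{\mathcal C})$, the closed $(1,1)$-form $\kappa(x)=\sum x_\gamma\,\gamma_*\kappa$ has zero harmonic part.

The spectral subspace of the Laplacian for $(0,\lambda]$ has finite $\Gamma$-dimension \cite{Ati}, \cite[\S5.2]{Eys}, and this dimension tends to $0$ with $\lambda$. So for small $\lambda$, the $x$ such that $\kappa(x)$ has no component in that subspace form a non-zero Hilbert $\Gamma$-module. Since $\Gamma$ is infinite, this is an infinite-dimensional vector space. Choose in it a real $x\ne0$ whose coefficient on $C$ is zero.

By the K\"ahler identities, $\kappa(x)=dd^c\psi$, where $\psi$ is a constant multiple of $\Lambda\Delta^{-1}\kappa(x)$. Then $h=\psi+\sum x_\gamma\,\gamma_*\varphi$ satisfies
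$$dd^ch=\sum x_\gamma[\gamma C].$$
So $h$ is pluriharmonic near $C$, and it is not constant there, by analytic continuation.

\emph{Step 3.} The function $h$ is constant on $C$, say zero. Near each point of $C$ it is the real part of a unique holomorphic function vanishing on $C$. These glue to a non-constant holomorphic function $f$ near $C$.

Write $\mathrm{div}f=C'+C''$, where $C'$ is supported on $C$ and $C''$ has no component in $C$. We have $\mathrm{div}f\cdot C\cdot\omega^{n-2}=0$ and $q(C',C)=0$. Hence $C''$ is disjoint from $C$. Thus the support of $C$ is a compact connected component of $f^{-1}(0)$, and $f$ is proper on a neighbourhood of it. Compact divisors then fill an open set, which contradicts $\gd(X)\ge2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm4}}

By Theorem \ref{thm1}(3), if $s>0$ and $H_s^2\ne0$, then $s=\gd(X)\le2$. So $\bH^2(\wt X)=H_0^2$ when $\gd(X)\ge3$, and Proposition \ref{divisors} applies.

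For the universal covering, the second $L_2$ Betti number of $\pi_1(X)$ is the $\Gamma$-dimension of the kernel of $\bH^2(\wt X)\to H^2(\wt X,\C)$. This kernel lies in $T_0$. If $\gd(X)\ge3$, it lies in $N_0\cap T_0=0$. \qed

\section{Integrality}

From now on $\Gamma$ is torsion-free.

\subsection{Geometric complexes}

For a constructible complex $K$ on a $\Gamma$-variety $S$, let $N_s^j(K)\subset\bH^j(S,K)$ be the closure of the space of classes vanishing outside some Zariski closed $Z$ with $\gd(Z)\le s$. Put
$$\Gr_s^j(K)=N_s^j(K)/N^j_{s-1}(K).$$
This is an additive functor of $K$. If $a:V\to S$ is a morphism from a $\Gamma$-manifold, Lemma \ref{support} and \eqref{mono} give $\Gr_s^j(Ra_*\C)=H_s^j(V)$. Call $K$ \emph{geometric} if it is a direct summand of a finite sum of shifts of such complexes $Ra_*\C$.

If $\gd(V)=s$ and $\mu:V'\to V$ is a modification, then $\mu^*$ and $\mu_*$ are inverse isomorphisms on $H_s$. Indeed, $\mu_*\mu^*=\mathrm{id}$, and the image of $\mu^*\mu_*-\mathrm{id}$ vanishes over a dense open subset of the base of the $\Gamma$-reduction if $\mu$ is an isomorphism there. This is the case in which we use the remark in \S6.3: the centre of $\mu$ has $\Gamma$-dimension less than $s$. For an arbitrary modification along smooth centres we use instead the blow-up formula.

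\begin{lem}\label{middle}
Let $c:V\to\Sigma$ be a surjective morphism of $\Gamma$-manifolds, with $\gd(\Sigma)=\dim\Sigma=s$. Let $P$ be a simple perverse sheaf, a shift of which is a summand of $Rc_*\C$. Then $\Gr_s^i(P)=0$ unless $P$ has full support and $i=0$.
\end{lem}

\begin{proof}
Proper closed subsets of $\Sigma$ have $\Gamma$-dimension less than $s$. So a class vanishing on a dense open set is zero in $\Gr_s$. On a small affine open set, $P$ is either zero or a local system in degree $-s$. This settles the case of smaller support, and the case $i>0$.

Put $d=\dim V$ and $h(P,i)=\dim_\Gamma\Gr^i_s(P)$. By \cite{BBD},
$$Rc_*\C[d]\cong\bigoplus_{P,k}P[-k]^{m(P,k)},\qquad m(P,k)=m(P,-k).$$
The hard Lefschetz theorem on $H_s(V)$ gives
$$0=\sum_jj\,\dim_\Gamma H_s^{d+j}(V)=\sum_{P,k,i}(k+i)\,m(P,k)\,h(P,i)=\sum_{P,k,i}i\,m(P,k)\,h(P,i).$$
All terms of the last sum are non-positive, so $h(P,i)=0$ for $i<0$.
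\end{proof}

\subsection{Generic quotients}

Let $V\to R$ be a surjective morphism of projective manifolds, where $V$ is a $\Gamma$-manifold. Suppose that $\wt V$ descends to a covering of a dense Zariski open subset of $R$. Then it descends to $R$. Indeed, a positive power of the meridian of any divisor of $R$ is the image of the boundary of a disc in $V$, so its monodromy is torsion, hence trivial. In particular $\Gamma$-reductions are morphisms of $\Gamma$-manifolds, and their targets satisfy $\gd(R)=\dim R$.

The absence of infinite chains passes from $\wt S$ to $\wt S'$ for any morphism $S'\to S$. It passes from $\wt S'$ to $\wt S$ if the morphism is surjective with connected fibres. Both facts follow from the properness of $\wt S'\to\wt S$.

\begin{lem}\label{quotient}
Let $S$ be a $\Gamma$-variety with $\gd(S)=s$, such that $\wt S$ has no infinite chain. There exist:
\begin{itemize}
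\item a Zariski open $S^\circ\subset S$ with $\gd(S\setminus S^\circ)<s$;
\item a finite disjoint union $\Sigma$ of $\Gamma$-manifolds, each of dimension and $\Gamma$-dimension $s$, such that $\wt\Sigma$ has no infinite chain;
\item a dense Zariski open $\Sigma^\circ\subset\Sigma$ and a proper continuous map $q:S^\circ\to\Sigma^\circ$, with algebraic graph, compatible with the coverings.
\end{itemize}
\end{lem}

\begin{proof}
Let $\nu:V\to S$ be the disjoint union of resolutions of the components of $\Gamma$-dimension $s$. Choose them so that the $\Gamma$-reductions form a morphism $h:V\to R$.

Call \emph{correspondence} an irreducible compact subvariety of $(\wt R\times\wt R)/\Gamma$ of $\Gamma$-dimension $s$. By \eqref{mono}, it dominates a component of $R$ under each projection. Both projections are generically finite, because no compact curve passes through a very general point of $\wt R$.

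Let $C$ be an irreducible component of $V\times_SV$. If $\gd(C)=s$, its image in $(\wt R\times\wt R)/\Gamma$ is a correspondence. Otherwise both of its images in $R$ are nowhere dense. Let $\cR$ be the smallest set of correspondences which contains those just obtained, and contains the dominant components of all composites of its members. At very general points of $\wt R$ it defines an equivalence relation.

\emph{The set $\cR$ is finite.} Let $x\in\wt R$ be very general. The fibres $h^{-1}(x')$, for $x'$ equivalent to $x$, are compact and connected. Their images in $\wt S$ are linked to one another by finite chains of such images. They therefore lie in a single compact analytic set $F$, since $\wt S$ has no infinite chain. No compact curve passes through $x'$, so $h^{-1}(x')$ is a connected component of the compact analytic set $\nu^{-1}(F)$. Hence there are finitely many $x'$. Distinct correspondences have disjoint fibres over $x$, and the claim follows.

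\emph{The quotient.} Choose a nowhere dense closed $Z\subset R$ outside which the union of $\cR$ is finite \'etale over the first factor, and which contains the first projections of the non-dominant components of composites of two members of $\cR$. Let $R^\circ$ be the set of points not related to any point of $Z$. It is open, dense and saturated, and $\cR$ is a finite \'etale equivalence relation on $\wt R^\circ$.

The classes are finite and $\Gamma$ is torsion-free, so $\Gamma$ acts freely on the set of classes. After shrinking, the quotient is a principal $\Gamma$-covering of a smooth affine variety $\Sigma^\circ$, and $R^\circ\to\Sigma^\circ$ is finite \'etale. The covering extends to a smooth projective compactification $\Sigma$, by the remark above.

Shrink $\Sigma^\circ$ further, so that $V^\circ=h^{-1}(R^\circ)$ avoids the projections of the $C$ with $\gd(C)<s$ and the preimages of the components of $S$ of smaller $\Gamma$-dimension. Then $V^\circ$ is a union of fibres of $\nu$, and the proper map $V^\circ\to\Sigma^\circ$ is constant on these fibres. The same is true on the coverings. This gives $S^\circ=\nu(V^\circ)$ and $q$.

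\emph{No infinite chain.} Let $S'$ be the closure of the graph of $q$ in $(\wt S\times\wt\Sigma)/\Gamma$. It is the image of a modification of $V$, and it is a $\Gamma$-variety with morphisms to $S$ and to $\Sigma$. Each component of $S'$ dominates a component of $\Sigma$. The very general fibres of $S'\to\Sigma$ are connected, by the construction of $\cR$. Since $\Sigma$ is normal, all fibres are connected. So the absence of infinite chains passes from $\wt S$ to $\wt S'$, and then to $\wt\Sigma$.
\end{proof}

\subsection{Ranks of morphisms}

The rank of a map of Hilbert $\Gamma$-modules is the $\Gamma$-dimension of the closure of its image.

\begin{prop}\label{rank}
Let $S$ be a $\Gamma$-variety such that $\wt S$ has no infinite chain. For every morphism $u:K\to K'$ of geometric complexes on $S$, the rank of $\Gr_s^j(u)$ is an integer.
\end{prop}

\begin{proof}
We use induction on $s$, for all $S$ at once. There is nothing to prove for $s=-1$. We may assume that $K$ and $K'$ are finite sums of shifts of complexes $Ra_*\C_V$.

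\emph{Step 1: reduction to $\gd(S)=s$.} By Theorem \ref{thm1}, $H_s(V)$ is the closed span of the Gysin images of spaces $H_s(W)$ with $\gd(W)=s$. Dually, it is separated by the restrictions to such $W$. Gysin maps and restrictions are induced by morphisms of complexes on $S$.

By continuity of $\dim_\Gamma$, the rank of $\Gr_s^j(u)$ is the supremum of the ranks of its composites with finite families of Gysin maps and of restrictions. A finite supremum of integers is an integer. So we may assume that all the $V$ have $\Gamma$-dimension $s$. We may then replace $S$ by the union of their images.

\emph{Step 2: passage to $\Sigma$.} Apply Lemma \ref{quotient}. Modify each $V$ over $S\setminus S^\circ$ so that $q\circ a$ extends to a morphism $c:V\to\Sigma$. This does not change $H_s(V)$, by Lemma \ref{support}. By properness, $c^{-1}(\Sigma^\circ)=a^{-1}(S^\circ)$.

Let $K_\Sigma,K'_\Sigma$ be the corresponding sums of shifts of the $Rc_*\C$. We obtain a map $\bar u:\bH^j(\Sigma,K_\Sigma)\to\bH^j(\Sigma,K'_\Sigma)$ which induces $\Gr_s^j(u)$. After restriction to $\Sigma^\circ$, it is induced by the morphism of complexes $u^\circ=Rq_*(u|_{S^\circ})$.

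\emph{Step 3: computation of the rank.} Decompose $K_\Sigma$ and $K'_\Sigma$ into shifts of simple perverse sheaves. Shrink $\Sigma^\circ$ so that it is affine and each of these sheaves is zero or a shifted local system on it. By Lemma \ref{middle}, only the summands $P[-j]$, with $P$ supported on a whole component of $\Sigma$, contribute to $\Gr_s^j$.

Consider a component $P[-j]\to P'[-k]$ of $u^\circ$. If $k>j$, it is zero. If $k<j$, it sends $\bH^0(\Sigma^\circ,P)$ to $\bH^{j-k}(\Sigma^\circ,P')=0$. If $k=j$, it is a scalar when $P\cong P'$ and zero otherwise. Classes vanishing on $\Sigma^\circ$ are zero in $\Gr_s$. So $\Gr_s^j(u)$ is given by a complex matrix on each isotypic component, and its rank is
$$\sum_Pr_P\,\dim_\Gamma\Gr_s^0(P),\qquad r_P\in\mathbb N .$$
Finally, \eqref{index} and Lemma \ref{middle} give
$$\dim_\Gamma\Gr_s^0(P)=\chi(\Sigma,P)-\sum_{t<s}\sum_i(-1)^i\dim_\Gamma\Gr_t^i(P).$$
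The sheaf $P$ is geometric and $\wt\Sigma$ has no infinite chain. The induction hypothesis, applied to the identity of $P$, shows that the right-hand side is an integer.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}

Assertion (1) is Proposition \ref{rank} for the identity of $\C_X$, summed over $s$.

For (2), let $X'\to R$ be the $\Gamma$-reduction, where $X'\to X$ is a sequence of blow-ups with smooth centres. If $\gd(X)\le1$, then $\wt R$ contains no compact curve. So $\wt R$, $\wt X'$ and $\wt X$ have no infinite chain, and (1) applies.

Let $\gd(X)\ge2$. By Theorem \ref{thm1}(3), $b_0^{(2)}=b_1^{(2)}=0$ and $\bH^2(\wt X)=H_0^2\oplus H_2^2$. The dimension of $H_0^2$ is an integer by Proposition \ref{divisors}. The space $H_2^2$ vanishes unless $\gd(X)=2$, which we now assume.

A blow-up changes $\bH^2$ by $\bH^0$ of the covering of its centre, which lies in $H_0$. So $H_2^2(X)=H_2^2(X')$. Write $h:X'\to R$. The summands of $Rh_*\C$ with full support are the intersection complexes of the local systems $R^kh_*\C$. By Lemma \ref{middle}, they contribute to $H_2$ in degree $k+2$ only. Hence $H_2^2(X')\cong H_2^2(R)$.

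The surface $R$ has $\bH^j(\wt R)=0$ for $j\ne2$, and $H_1^2(R)=0$. Therefore
$$\dim_\Gamma H_2^2(R)=\chi(R)-\dim_\Gamma H_0^2(R),$$
which is an integer by Proposition \ref{divisors}. This proves that $b_2^{(2)}$ is an integer. For $n\le3$, Poincar\'e duality and \eqref{index} give the remaining Betti numbers. \qed

\section*{Concluding remarks}

We do not prove integrality for coverings with infinite chains in dimension $n\ge4$. The hypothesis enters only through the finiteness of $\cR$ in Lemma \ref{quotient}. Without it, the matrices in Step 3 of Proposition \ref{rank} have entries in an infinite-dimensional algebra of correspondences. In degree two, Proposition \ref{divisors} overcomes this by positivity. An analogue in higher degrees is missing.

For groups with unbounded torsion, Theorem \ref{thm4} turns rationality into a geometric question. Can a threefold with $\gd(X)=3$ carry infinitely many divisors with compact lifts, and can the sum of the $|\Gamma_E|^{-1}$ then be irrational? Our proofs also use an ample line bundle, notably in Lemma \ref{inflate}, and we leave the non-projective K\"ahler case open.

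\end{document}
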